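\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Conclusion}[Theorem]{Conclusion}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Convention}[Theorem]{Convention}
\newenvironment{Proof}[1]{\par\noindent{\bf Proof of the #1.}}{\par\bigskip}
\newcommand{\eop}[1]{\hfill$\bigstar_{\ref{#1}}$}
\newcommand{\rest}{\mathord{\upharpoonright}}
\newcommand{\ind}{\mathrel{\smile\hspace{-0.72em}|\hspace{0.42em}}}
\newcommand{\Dom}{{\rm Dom}}
\newcommand{\cf}{{\rm cf}}
\newcommand{\tp}{{\rm tp}}
\newcommand{\Autf}{{\rm Autf}}
\newcommand{\UU}{{\cal U}}
\newcommand{\bt}{{\bf t}}
\newcommand{\val}[1]{[\![#1]\!]}

\begin{document}

\title{On the existence of a single universal model\\ for simple theories}
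\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\mu<\lambda$ be any uncountable regular cardinals. We show it consistent that $2^\mu$ is arbitrarily large and every simple theory of size $<\mu$ has a universal model of size $\lambda$. The distance from $\mu$ to $\lambda$ is unrestricted, and no higher amalgamation is assumed. The main tool is an amalgamation theorem valid in all simple theories: although $4$-amalgamation may fail, each instance of the independence theorem has one solution which is compatible with all the $4$-amalgamation problems lying above it.

The class of theories cannot be enlarged in our model when $\lambda\ge\mu^{++}$. For example, it is consistent that a countable complete theory has a universal model of size $\aleph_3$ if and only if it is simple.
\end{abstract}

\section{Introduction.}

A model of a complete theory $T$ is {\em universal in $\lambda$} if it has size $\lambda$ and every model of $T$ of size $\lambda$ embeds into it elementarily. Such a model exists when $2^{<\lambda}=\lambda>|T|$. We are concerned with the opposite situation, in which $2^\mu>\lambda$ for some $\mu<\lambda$.

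S.~Shelah has proposed using this situation to classify unstable theories, with the simple theories of \cite{Sh93} as natural candidates for the good side. The known evidence is of two kinds.
\begin{enumerate}
\item For $\mu=\mu^{<\mu}>|T|$ and $T$ simple, it is consistent that $2^\mu$ is large and some $\mu^{++}$ models of size $\mu^+$ are jointly universal. This is the work of M.~D\v zamonja and S.~Shelah \cite{DjSh614}, continuing \cite{Sh457} and \cite{Sh500}. It produces a family rather than a model, and only in the cardinal $\mu^+$. It also covers some non-simple theories, such as that of triangle-free graphs.
\item Shelah \cite{Sh175a} obtained a single universal graph in an arbitrary regular $\lambda$ with $\mu<\lambda<2^\mu$. A.~Mekler \cite{Me} adapted the method to classes satisfying higher amalgamation conditions. Simple theories need not satisfy those conditions: $4$-amalgamation of models already fails for the generic tetrahedron-free $3$-hypergraph, see \cite{Ul}.
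\end{enumerate}
The problem of passing from a small family to one model is raised in \cite{Dz}. In contrast with 1 and 2, M.~Kojman and Shelah \cite{KjSh409} proved that linear orders have no universal in a regular $\lambda$ with $\mu^+<\lambda<2^\mu$. In \cite{Sh1164} Shelah asks whether simplicity is the dividing line for such cardinals.

Our main result, Conclusion \ref{conclus}, gives a single universal model for every simple theory of size $<\mu$, in any regular $\lambda>\mu$, with $2^\mu$ as large as desired. It applies, for instance, to pseudofinite fields, to fields with a generic automorphism and to the hypergraph just mentioned. For $\lambda\ge\mu^{++}$, Conclusion \ref{exact} shows that in a suitable model of set theory no other theory of size $<\mu$ has even a small universal family in $\lambda$.

Let us describe the difficulty and how it is met. The universal model $U$ is built by an iteration of length $\lambda$. As in \cite{Sh175a}, the models to be embedded are sent into almost disjoint parts of $U$, and each point is embedded only after its type has been decided. To prove the chain condition we amalgamate two conditions, going up the iteration. If $\lambda=\mu^+$, their common part can be taken to lie below everything else. If $\lambda>\mu^+$ it cannot. We may have to fix the joint type of three points $d,e,e'$ and only later meet a common point $c$, whose types over $de$, $de'$ and $ee'$ are all dictated to us. The last of these is given by a name which can depend on our choice for $dee'$. This is a $4$-amalgamation problem posed by an opponent who has seen our move.

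In \S\ref{safe} we prove that every simple theory has a move which is good against all replies. The heart of the matter is Theorem \ref{bipyramid}, by which two cones over the same hollow triangle can always be amalgamated. The language for this is set up in \S\ref{systems}, the forcing is in \S\ref{forcing}, and non-simple theories are treated in \S\ref{negative}.

Several ingredients are borrowed. Independent systems of models come from \cite[Ch.~XII]{Sh-c}; for simple theories see \cite{Ul}. Closing sets under small bases in order to make them independent is the device known in algebra as Hill's lemma. The use of forking to get a chain condition goes back to \cite{Sh93} and \cite{Sh500}. The almost disjoint families are J.~Baumgartner's \cite{Ba}, and \S\ref{negative} elaborates the familiar argument, found in \cite{KjSh409}, that Cohen subsets destroy universality.

We treat one regular $\lambda$ at a time. We do not address the question of M.~Po\'or and Shelah \cite{PoSh} in which $\mu$ is a singular strong limit. The non-existence result of \S\ref{negative} holds in a class of forcing extensions and is not claimed in ZFC.

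\begin{Convention}
(1) Theories are complete and have infinite models, and $|T|\ge\aleph_0$. Embeddings are elementary. Tuples may have any length, finite or infinite, and live in a monster model. A set is called a model if it is the universe of a small elementary submodel.

\noindent(2) $\Autf(A)$ is the group generated by the automorphisms which fix pointwise some model containing $A$. We write $c\equiv^{\rm Ls}_A c'$ if $c,c'$ are conjugate under this group. Over a model this just means having the same type.

\noindent(3) In forcing, $p\le q$ means that $q$ is the stronger condition.
\end{Convention}

\section{Independent systems.}\label{systems}

In this section and the next, $T$ is a fixed simple theory and $\ind$ denotes nonforking independence.

\begin{Fact}\label{simple} (\cite{Ki}, \cite{KP}; see \cite[Ch.~2]{Wa})

\noindent(1) The relation $\ind$ is invariant, symmetric, monotone, base monotone and transitive, and it satisfies finite character and extension. For finite $a$ and any $B$ there is $C\subseteq B$ with $|C|\le|T|$ and $a\ind_C B$. A type which is finitely satisfiable in a model does not fork over it.

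\noindent(2) [Independence theorem] Suppose that $A\subseteq B_1\cap B_2$, $B_1\ind_A B_2$, $c_l\ind_A B_l$ for $l=1,2$, and $c_1\equiv^{\rm Ls}_A c_2$. Then there is $c$ with $c\ind_A B_1B_2$ and $c\equiv^{\rm Ls}_{B_l}c_l$ for $l=1,2$.
\end{Fact}

In (2) we may also require $c\ind_A B$ for any given $B\supseteq B_1B_2$. [Why? Take a model $N\supseteq B_1B_2$ independent from $c$ over $B_1B_2$, and pass to a nonforking extension of $\tp(c/N)$.]

\begin{Definition}\label{diagram}
(1) A {\em frame} is a well founded partial order. A subset of a partial order is {\em closed} if it is closed downwards.

\noindent(2) For a frame $I$, let $\widehat I$ be the set of its finite antichains, including $\emptyset$. We put $s\le t$ if each element of $s$ is below or equal to an element of $t$.

\noindent(3) Let $D\subseteq\widehat I$ be closed and non-empty. For a family of tuples $\langle a_s:s\in D\rangle$ and $A\subseteq D$, write $a[A]=\bigcup_{s\in A}a_s$. The meaning of $a[\le s]$, $a[<s]$ and $a[\not\ge s]$ is the obvious one, within $D$. The family is a {\em diagram on $D$} if for every $s\in D$
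\begin{description}
\item{(a)} $a[\le s]$ is a model,
\item{(b)} $a_s\ind_{a[<s]}a[\not\ge s]$.
\end{description}

\noindent(4) A {\em system on $D$} is the type of a diagram on $D$, in variables $\langle x_s:s\in D\rangle$. The lengths of the $x_s$ are part of the system. For closed $X\subseteq I$, a system {\em on $X$} means a system on $\widehat X$, and similarly for restrictions. Two systems {\em agree} if they have the same restriction to the intersection of their domains.

\noindent(5) A system is {\em narrow} if each element of the frame has at most $|T|$ predecessors and each $x_s$ has length $|T|$.
\end{Definition}

The order $\widehat I$ is well founded. [Why? The natural sum of the ordinals $\omega^{{\rm rk}(u)}$ for $u\in s$ increases strictly with $s$.] For closed $X,Y\subseteq I$ we have $\widehat X\cap\widehat Y=\widehat{X\cap Y}$. Moreover $\wideh X$ is directed, so $a[\widehat X]$ is a model. On the other hand, $\widehat X\cup\widehat Y$ is usually smaller than $\widehat{X\cup Y}$.

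\begin{Claim}\label{basic}
(1) In a diagram, $a[A]\ind_{a[A\cap B]}a[B]$ for all closed $A,B$.

\noindent(2) If a family restricts to diagrams on $D_1$ and $D_2$, and $a[D_1]\ind_{a[D_1\cap D_2]}a[D_2]$, then it is a diagram on $D_1\cup D_2$.

\noindent(3) Any two agreeing systems are contained in a system on $\widehat I$. If they are narrow, and the elements of $I$ have at most $|T|$ predecessors, this system can be chosen narrow.

\noindent(4) A directed union of systems is a system.

\noindent(5) Given systems $\tau_i$ on $D_i$, the systems on $\bigcup_iD_i$ which contain every $\tau_i$ form a closed subset of the Stone space.
\end{Claim}

\begin{Proof}{Claim}
(1) Well order $A\setminus B$ compatibly with $\le$. For $s\in A\setminus B$, let $A_s$ consist of $A\cap B$ and the earlier elements. By (b), $a_s\ind_{a[A_s]}a[B]$. Now use transitivity and finite character.

(2) Let $s\in D_1$, say, and let $E_l=\{t\in D_l:t\not\ge s\}$. By (1) in $D_2$, the hypothesis and transitivity, $a[E_2]\ind_{a[E_2\cap D_1]}a[D_1]$. Since $E_2\cap D_1\subseteq E_1\subseteq D_1$, we get $a_s\ind_{a[E_1]}a[E_2]$. Together with $a_s\ind_{a[<s]}a[E_1]$ this gives (b).

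(4) follows from finite character.

(3) Realize the two systems independently over their common part and apply (2). Next suppose we have a diagram on $D$, and $s$ is minimal outside $D$. Choose $a_s$ so that $a[\le s]$ is a model and $a_s\ind_{a[<s]}a[D]$. By (2) we get a diagram on $D\cup\{s\}$. Continue, using (4) at limits. In the narrow case $|a[<s]|\le|T|$, so $a_s$ can be given length $|T|$.

(5) The type of $a[\le s]$ is fixed by some $\tau_i$. By symmetry, (b) says that $a[\not\ge s]$ satisfies no formula over $a[\le s]$ which forks over $a[<s]$, and the list of these formulas depends only on that type. \eop{basic}
\end{Proof}

\begin{Claim}\label{three}
Let $X_1,X_2,X_3\subseteq I$ be closed and let $\tau_i$ be pairwise agreeing systems on $X_i$. Then some system on $\widehat X_1\cup\widehat X_2\cup\widehat X_3$ contains all three. Hence so does some system on $X_1\cup X_2\cup X_3$.
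\end{Claim}

\begin{Proof}{Claim}
For $\{i,j,k\}=\{1,2,3\}$ let $V_k=X_i\cap X_j$, and let $W=X_1\cap X_2\cap X_3$. Realize $\tau_3\rest(\widehat V_1\cup\widehat V_2)$. The sets $a[\widehat V_1]$ and $a[\widehat V_2]$ are independent over the model $a[\widehat W]$. The systems $\tau_2$ and $\tau_1$ prescribe types over these two sets for the variables of $\widehat V_3$, and both are nonforking extensions of one type over $a[\widehat W]$. By the independence theorem and Claim \ref{basic}(2) we get a diagram on $\widehat V_1\cup\widehat V_2\cup\widehat V_3$ which agrees with each $\tau_k$.

Now for $k=1,2,3$ in turn, $\widehat X_k$ meets the domain built so far in $\widehat V_i\cup\widehat V_j$. Realize $\tau_k$ independently over this part, and use Claim \ref{basic}(2) again. The last assertion follows by Claim \ref{basic}(3). \eop{three}
\end{Proof}

To {\em amalgamate} two or three systems will mean to apply this Claim. Narrow systems can be amalgamated to a narrow one.

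\begin{Definition}
A {\em presentation of length $\alpha$} is a frame on the ordinal $\alpha$, whose order is included in the usual one, together with a narrow system on it.
\end{Definition}

\begin{Claim}\label{present}
Let $t_\emptyset$ be a narrow system on $\emptyset$, and let $M\models T$ have size $\lambda$. There is a presentation of length $\lambda$ containing $t_\emptyset$, with a realization $a$ such that $M\subseteq a[\widehat\lambda]$.
\end{Claim}

\begin{Proof}{Claim}
Let $M=\{m_\alpha:\alpha<\lambda\}$ and start with any realization of $t_\emptyset$. Given the diagram on $\widehat\alpha$, choose a closed $C\subseteq\alpha$ with $|C|\le|T|$ and $m_\alpha\ind_{a[\widehat C]}a[\widehat\alpha]$. Declare $C$ to be the set of predecessors of $\alpha$. Let $a_{\{\alpha\}}$ enumerate a model of size at most $|T|$ which contains $a[\widehat C]m_\alpha$ and is independent from $a[\widehat\alpha]$ over this set. By transitivity $a_{\{\alpha\}}\ind_{a[\widehat C]}a[\widehat\alpha]$. Complete to a diagram on $\widehat{\alpha+1}$ as in Claim \ref{basic}(3). \eop{present}
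\end{Proof}

\section{Safe amalgams.}\label{safe}

In Claim \ref{natural} and Theorem \ref{bipyramid} the frames are finite and trivially ordered, so $\widehat I$ is the power set of $I$. We write sets without braces, so that $z12$ is $\{z,1,2\}$. The letters $i,j,k$ in Claim \ref{natural} list $1,2,3$ in some order.

The first step is to find a copy $z$ of a vertex which can be attached to a hollow triangle without regard to how the triangle is filled. It is here that we use that the base is a model.

\begin{Claim}\label{natural}
Let $F_0,F_1$ be systems on $123$ with the same restrictions to $12$, $13$ and $23$. Then there are systems $H_0\supseteq F_0$ and $H_1\supseteq F_1$ on $z123$, with the same restrictions to each $zij$, whose restriction to $z$ is the copy of $F_0\rest 1$ obtained by renaming $1$ as $z$.
\end{Claim}

\begin{Proof}{Claim}
Realize $F_0,F_1$ by diagrams $a,b$ such that $a_\emptyset=b_\emptyset$, and let $M$ be the model enumerated by this tuple. Let $\pi_{ij}:a[\le ij]\to b[\le ij]$ be the isomorphism sending each $a_s$ to $b_s$. Choose an ultrafilter $\UU$ on tuples from $M$ whose average type over $M$ is $\tp(a_1/M)$. Take a model $N$ containing both diagrams, and embed the ultrapower $N^\UU$ into the monster over $N$. Let $a_z=b_z$ be the tuple represented by the identity function. It lies in $M^\UU$, it realizes $\tp(a_1/M)$, and $a_z\ind_M N$ by finite satisfiability. So $a$ and $b$ remain diagrams when $a_z$ and $b_z$ are added.

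Extend the elementary map $\pi_{ij}^\UU$ to an automorphism $\alpha_{ij}=\alpha_{ji}$ of the monster, and let $C_i=b[\le i]\cup b_z$. We have
\begin{description}
\item{$(\ast)$} $\alpha_{ij}\alpha_{ik}^{-1}\in\Autf(C_i)$,
\item{$(\ast\ast)$} $\alpha_{ij}(a_s)=b_s$ whenever $s\subseteq zij$ and $b_s$ is defined.
\end{description}
[Why $(\ast)$? This automorphism fixes pointwise the model $b[\le i]^\UU\supseteq C_i$.]

Extend $a$ to a diagram on all the subsets of $z123$. We define $b_{zi}$ for $i=1,2,3$ in turn, modifying the automorphisms so as to keep $(\ast)$ and $(\ast\ast)$. Let $D$ be the current domain of $b$. Let $D_j$ be the set of $s\in D$ with $s\subseteq zij$, and define $D_k$ likewise. Then $b[D_j\cap D_k]=C_i$, so $b[D_j]\ind_{C_i}b[D_k]$. Put $c_j=\alpha_{ij}(a_{zi})$ and $c_k=\alpha_{ik}(a_{zi})$. By $(\ast\ast)$ we have $c_j\ind_{C_i}b[D_j]$ and $c_k\ind_{C_i}b[D_k]$. By $(\ast)$ we have $c_j\equiv^{\rm Ls}_{C_i}c_k$. The independence theorem gives $b_{zi}\ind_{C_i}b[D]$ together with
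\[
\gamma_j\in\Autf(b[D_j]),\quad \gamma_k\in\Autf(b[D_k]),\quad\gamma_j(c_j)=\gamma_k(c_k)=b_{zi}.
\]
Replace $\alpha_{ij}$ by $\gamma_j\alpha_{ij}$ and $\alpha_{ik}$ by $\gamma_k\alpha_{ik}$. Then $(\ast\ast)$ holds. So does $(\ast)$, because $b[D_j]\supseteq C_i\cup C_j$ and $b[D_k]\supseteq C_i\cup C_k$.

Next, for each $s=zij$, let $b_s$ realize a nonforking extension of $\tp(\alpha_{ij}(a_s)/b[<s])$ to everything defined so far. Finally add $b_{z123}$ as in Claim \ref{basic}(3). Let $H_0,H_1$ be the types of $a,b$. \eop{natural}
\end{Proof}

\begin{Theorem}\label{bipyramid}
Suppose we are given pairwise agreeing systems on the six sets
\[
c_012,\ c_023,\ c_031,\qquad c_112,\ c_123,\ c_131.
\]
Then some system on $c_0c_1123$ contains all six.
\end{Theorem}

\begin{Proof}{Theorem}
Write $c$ for $c_0c_1$. It suffices to find pairwise agreeing systems on $c12$, $c23$ and $c31$ which contain the given ones, since these can be amalgamated. Going around the triangle produces three such systems, except that the last may disagree with the first on $c1$. We repair this using a copy $z$ of the vertex $1$.

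\underline{Step I}. For $k<2$, amalgamate the three given systems involving $c_k$ to a system $G_k$ on $c_k123$. Apply Claim \ref{natural} to $G_0\rest123$ and $G_1\rest 123$, obtaining $H_0,H_1$. Amalgamate $G_0\rest c_01$ and $G_1\rest c_11$ to a system $\sigma$ on $c1$. Let $\sigma^z$ be its copy on $cz$, with $1$ renamed as $z$.

Amalgamate $\sigma$, $\sigma^z$ and $H_0\rest z1$ to a system $J$ on $cz1$. For $k<2$, amalgamate $G_k$, $H_k$ and $J\rest c_kz1$ to a system $G_k^+$ on $c_kz123$. Note that $G_0^+$ and $G_1^+$ have the same restriction to each $zij$.

\underline{Step II}. Any system on $czi$ which agrees with $G_0^+$ and $G_1^+$ can be amalgamated with $G_0^+\rest c_0zij$ and $G_1^+\rest c_1zij$. The result is a system on $czij$ which again agrees with both $G_k^+$. Doing this three times, we get
\[
J_{12}\supseteq J\mbox{ on }cz12,\qquad J_{23}\supseteq J_{12}\rest cz2\mbox{ on }cz23,\qquad J_{31}\supseteq J_{23}\rest cz3\mbox{ on }cz31.
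\]
Let $J'=J_{31}\rest cz1$. It need not equal $J$, but the two have the same restrictions to $c_0z1$, to $c_1z1$ and to $cz$.

\underline{Step III}. We now let $z$ take the place of $1$ at the start of the path. Let $E$ be the copy of $J_{12}\rest c12$ on $cz2$. Then $E\rest cz=\sigma^z=J'\rest cz$ and $E\rest c2=J_{23}\rest c2$. Amalgamate $J_{23}\rest c23$ and $J_{31}\rest c31$ to a system on $c123$. This system, $E$ and $J'$ agree pairwise. Amalgamate them to a system $L$ on $cz123$.

\underline{Step IV}. Since $L\supseteq J'$, the three systems
\[
L\rest c_0z123,\qquad L\rest c_1z123,\qquad J
\]
agree pairwise. Amalgamate them to $L'$. Consider $L'\rest c23$, $L'\rest c31$, and the copy of $L'\rest cz2$ on $c12$. They agree on $c2$ and on $c3$. They also agree on $c1$, because $L'\supseteq J$ contains both $\sigma$ and $\sigma^z$. Finally, $L'$ and $L$ coincide on each $c_kz123$, so these three systems contain the six given ones. \eop{bipyramid}
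\end{Proof}

We return to arbitrary frames.

\begin{Definition}\label{triple}
(1) A {\em triple} $\bt$ consists of a frame $I=X_1\cup X_2\cup X_3$, with each $X_i$ closed, and pairwise agreeing systems $\tau_i$ on $X_i$. A {\em solution} of $\bt$ is a system on $\widehat X_1\cup\widehat X_2\cup\widehat X_3$ containing every $\tau_i$.

\noindent(2) A triple $\bt'$ {\em extends} $\bt$ if $I$ is a closed subframe of $I'$, $X_i=X_i'\cap I$ and $\tau_i=\tau_i'\rest X_i$ for each $i$.

\noindent(3) A solution $F$ of $\bt$ is {\em safe} if every extension of $\bt$ has a solution containing $F$.
\end{Definition}

Extension is transitive, and a solution of an extension of $\bt$ restricts to a solution of $\bt$. By Claims \ref{basic}(5) and \ref{three}, the solutions of a triple form a non-empty compact space.

\begin{Claim}\label{directed}
Let $\bt^0,\bt^1$ extend $\bt$, and suppose that their frames satisfy $I^0\cap I^1=I$. Then they have a common extension.
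\end{Claim}

\begin{Proof}{Claim}
Give $I^0\cup I^1$ the union of the two orders. Label each $s\in\bigcup_{i,k}\widehat{X^k_i}$, where $s\subseteq I^k$, by the set
\[
\ell(s)=\{i:s\not\subseteq X_i^k\}\cup\{c_k:s\not\subseteq I\}.
\]
For $s\subseteq I$ this does not depend on $k$. The map $\ell$ is order preserving, and $\widehat{X_i^k}$ is the set of $s$ whose label is contained in $\{c_k,1,2,3\}\setminus\{i\}$. More generally, for $L$ contained in such a set, $\{s:\ell(s)\subseteq L\}$ has the form $\widehat Y$, where $Y$ is an intersection of some of the sets $X_j^k$ and $I$.

Group together the variables having the same label. By Claim \ref{basic}(1), this turns the $\tau_i^k$ into six pairwise agreeing systems as in Theorem \ref{bipyramid}. Realize the system given by that theorem, and ungroup the variables. Each of the six pieces realizes its $\tau_i^k$. By Claim \ref{basic}(1), it is independent from any union of the other pieces over their common part. So by Claim \ref{basic}(2) we have a diagram on $\bigcup_{i,k}\widehat{X_i^k}$. Extend it to $I^0\cup I^1$. The restrictions of its type to the sets $X_i^0\cup X_i^1$ form a common extension. \eop{directed}
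\end{Proof}

\begin{Theorem}\label{safethm}
(1) If $F$ is a safe solution of $\bt$ and $\bt'$ extends $\bt$, then $\bt'$ has a safe solution containing $F$.

\noindent(2) Let $\langle\bt_j:j<\delta\rangle$ be a chain of extensions, with an increasing chain of safe solutions $F_j$. Then $\bigcup_jF_j$ is a safe solution of $\bigcup_j\bt_j$.

\noindent(3) Every triple has a safe solution. If the frame is empty, the unique solution is safe.
\end{Theorem}

\begin{Proof}{Theorem}
(1) For an extension $\bt''$ of $\bt'$, let $K(\bt'')$ be the set of solutions of $\bt'$ which contain $F$ and are contained in a solution of $\bt''$. This set is non-empty, as $\bt''$ extends $\bt$ and $F$ is safe. It is closed, being a continuous image of a compact set. It is unchanged by renaming the new elements of $\bt''$, and it can only shrink when $\bt''$ is extended. By Claim \ref{directed}, the sets $K(\bt'')$ have the finite intersection property. Any point of their intersection is as required.

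(2) An extension $\bt'$ of the union extends each $\bt_j$. So the sets of solutions of $\bt'$ containing $F_j$ form a decreasing chain of non-empty compact sets.

(3) The second sentence is Claim \ref{three}, and the first follows from it by (1). \eop{safethm}
\end{Proof}

The forcing will confront us with many triples at once. We handle them one after another.

\begin{Definition}\label{good}
A {\em configuration} consists of a frame $S=X\cup Y$, with $X,Y$ closed, and a well ordered sequence $\langle Z_k:k<\kappa\rangle$ of closed sets such that $Z_k\cap Z_l\subseteq X\cap Y$ for $k\ne l$. Put
\[
W_k=(X\cap Y)\cup\bigcup_{l<k}Z_l,\qquad X_k=W_k\cup(Z_k\cap X),\qquad Y_k=W_k\cup(Z_k\cap Y).
\]
Let $C\subseteq S$ be closed and let $t$ be a system on $C$. For each $k<\kappa$, the restrictions of $t$ to $X_k\cap C$, $Y_k\cap C$ and $Z_k\cap C$ form a triple, and $t$ restricts to a solution of it. We call $t$ {\em good} if all these solutions are safe.
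\end{Definition}

By Theorem \ref{safethm}, every system on $\emptyset$ is good, and the union of an increasing chain of good systems is good.

\begin{Claim}\label{online}
Let $C\subseteq C'$ be closed subsets of a configuration, and let $t$ be a good system on $C$. Suppose that $\tau_X$, $\tau_Y$ and $\tau_k$ $(k<\kappa)$ are systems on $X\cap C'$, $Y\cap C'$ and $Z_k\cap C'$, which agree with one another and with $t$. Then some good system on $C'$ contains $t$ and all of them. It can be chosen narrow if they are narrow.
\end{Claim}

\begin{Proof}{Claim}
Intersecting everything with $C'$, we may assume that $C'=S$. We build an increasing continuous sequence of systems $t_k$ on $W_k$, for $k\le\kappa$, each agreeing with $t$, $\tau_X$ and $\tau_Y$. Start with $t_0=\tau_X\rest(X\cap Y)$.

Given $t_k$, amalgamate $t_k$, $\tau_X\rest(X\cap W_{k+1})$ and $t\rest(X_k\cap C)$ to a system $\rho_X$ on $X_k$. Define $\rho_Y$ on $Y_k$ symmetrically. We have
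\[
X_k\cap Y_k=W_k,\qquad X_k\cap Z_k=X\cap Z_k,\qquad Y_k\cap Z_k=Y\cap Z_k.
\]
Hence $\rho_X,\rho_Y,\tau_k$ form a triple, with frame $W_{k+1}$. It extends the $k$-th triple induced by $t$. By Theorem \ref{safethm}(1) it has a safe solution $F$ which agrees with $t$. By Claim \ref{basic}(3) there is a system $t_{k+1}$ on $W_{k+1}$ containing $F$ and $t\rest(W_{k+1}\cap C)$. It agrees with $\tau_X$ and $\tau_Y$, since $X\cap W_{k+1}\subseteq X_k$ and $Y\cap W_{k+1}\subseteq Y_k$.

At the end, amalgamate $t_\kappa$, $\tau_X$ and $t\rest((W_\kappa\cup X)\cap C)$. The result agrees with $\tau_Y$, because $(W_\kappa\cup X)\cap Y\subseteq W_\kappa$. Amalgamate it with $\tau_Y$ and $t$. \eop{online}
\end{Proof}

\section{Universals in $\lambda$.}\label{forcing}

\begin{Theorem}\label{universal}
Suppose that in $V$
\begin{description}
\item{(A)} $\aleph_0<\mu=\mu^{<\mu}<\lambda=\cf(\lambda)=\lambda^{<\mu}<\theta=\theta^\lambda$,
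\item{(B)} there are $\theta$ subsets of $\lambda$, each of size $\lambda$, any two of which meet in fewer than $\mu$ points.
\end{description}
Then there is a forcing notion $P$ such that
\begin{description}
\item{(a)} $P$ is $(<\mu)$-complete and $\mu^+$-cc,
\item{(b)} in $V^P$ we have $2^\mu=2^\lambda=\theta$,
\item{(c)} in $V^P$ every simple theory of size $<\mu$ has a universal model in $\lambda$.
\end{description}
\end{Theorem}

Hypothesis (B) can be forced, and we shall obtain the following.

\begin{Conclusion}\label{conclus}
Assume GCH, and let $\mu<\lambda<\theta$ be uncountable regular cardinals. There is a cofinality preserving extension, with no new sequences of length $<\mu$, in which $2^\mu=\theta$ and every simple theory of size $<\mu$ has a universal model in $\lambda$.
\end{Conclusion}

\begin{Remark}
Here is the plan. We fix a frame of size $\lambda$, divided into $\lambda$ heights, and force a system on it one height at a time. All the $\theta$ possible names for presentations are listed in advance. The $\xi$-th is embedded using only heights from a set $A_\xi$, and these sets are almost disjoint. When two conditions are amalgamated, the indices $\xi$ which they share give the sets $Z_k$ of a configuration. The systems on these sets are revealed gradually, and we answer using Claim \ref{online}.

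The Conclusion is proved at the end of the section.
\end{Remark}

\noindent{\bf Proof of the Theorem.} Up to renaming, there are at most $\mu$ simple theories of size $<\mu$, and our forcing will add no new ones. Choose one representative of each, and partition $\lambda$ into sets $H_T$ of size $\lambda$, one for each representative $T$. Fix a narrow system $t_\emptyset^T$ on $\emptyset$. From now on all systems and presentations for $T$ are narrow and contain $t^T_\emptyset$.

\begin{Definition}
(1) We define the frame $I^T$ by induction on $\beta\in H_T$. Its elements of {\em height} $\beta$ are the triples $(\beta,C,\epsilon)$, where $\epsilon<\mu$ and $C$ is a closed set of at most $|T|$ elements of smaller height. The predecessors of $(\beta,C,\epsilon)$ are the members of $C$. We call the elements {\em atoms}, and $I^T_\beta$ is the set of those of height $<\beta$. Note that $|I^T|=\lambda$.

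\noindent(2) Let ${\cal Q}$ be the set of all $(X,t,e)$ such that, for some $T$, $X\subseteq I^T$ is closed and has size $<\mu$, $t$ is a system on $X$, and $e$ is a partial function from $\theta$ to $\mu$ of size $<\mu$. Let ${\cal D}$ be the set of partial functions from $\lambda$ to ${\cal Q}$ of size $<\mu$. Thus $|{\cal D}|=\theta$.

\noindent(3) A {\em statement about $\alpha$} is either an assertion that one given ordinal $<\alpha$ precedes another, or a formula of $T$ in variables from the tuples $x_s$, for finite $s\subseteq\alpha$. We identify a presentation with the set of its statements. A {\em code} for $T$ is a function $K$ assigning to each statement about $\lambda$ a subset of ${\cal D}$ of size $\le\mu$.
\end{Definition}

As $\theta^\lambda=\theta$, we can list all pairs consisting of a theory and a code for it as $\langle(T_\xi,K_\xi):\xi<\theta\rangle$. By (B) choose sets $A_\xi\subseteq H_{T_\xi}$ of size $\lambda$ with $|A_\xi\cap A_\eta|<\mu$ for $\xi\neq\eta$. Let $g_\xi$ be the increasing enumeration of $A_\xi$. Since $\lambda>\mu$ is regular, we may thin out $A_\xi$ so that
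\begin{equation}\label{delay}
\varphi\mbox{ a statement about }\alpha+1\ \ \&\ \ d\in K_\xi(\varphi)\ \Longrightarrow\ \Dom(d)\subseteq g_\xi(\alpha).
\end{equation}

\begin{Definition}\label{iteration}
We let $P=P_\lambda$ in the following $(<\mu)$-support iteration $\langle P_\beta,Q_\beta\rangle$. Each $Q_\beta$ will be a subset of ${\cal Q}$. A member of ${\cal D}$ is regarded as a condition whenever it defines one. In $V[G_\beta]$ we shall have
\begin{description}
\item{(i)} for each $T$, a system $U^T_\beta$ on $I^T_\beta$,
\item{(ii)} for each $\xi$, a presentation $M_\xi^\beta$ for $T_\xi$ of length ${\rm otp}(A_\xi\cap\beta)$,
\item{(iii)} for each $\xi$, an isomorphism $f_\xi^\beta$ from the frame of $M_\xi^\beta$ onto a closed set $B_\xi^\beta\subseteq I_\beta^{T_\xi}$. It sends each $\gamma$ to an atom of height $g_\xi(\gamma)$, and it carries the system of $M_\xi^\beta$ to $U_\beta^{T_\xi}\rest B_\xi^\beta$.
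\end{description}
These objects increase continuously with $\beta$. At $\beta\in H_T$ only $U^T$ and the objects with $\beta\in A_\xi$ change. We drop the superscript $T$.

Suppose that $\beta=g_\xi(\alpha)$. Consider the set of statements $\varphi$ about $\alpha+1$ with $K_\xi(\varphi)\cap G_\beta\ne\emptyset$. If it is a presentation of length $\alpha+1$ extending $M_\xi^\beta$, let it be $M_\xi^{\beta+1}$. Otherwise choose any such presentation in $V[G_\beta]$. Let $C$ be the image under $f_\xi^\beta$ of the set of predecessors of $\alpha$. For $\epsilon<\mu$ put
\[
u^\beta_{\xi,\epsilon}=(\beta,C,\epsilon).
\]
Let $\tau^\beta_{\xi,\epsilon}$ be the system on $B_\xi^\beta\cup\{u^\beta_{\xi,\epsilon}\}$ obtained from $M_\xi^{\beta+1}$ through $f_\xi^\beta\cup\{(\alpha,u^\beta_{\xi,\epsilon})\}$.

The forcing $Q_\beta$, ordered by inclusion in each coordinate, consists of those $(X,t,e)\in{\cal Q}$ such that
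\begin{description}
\item{$(\alpha)$} $X\subseteq I_{\beta+1}$, and $t$ agrees with $U_\beta$,
\item{$(\beta)$} if $\xi\in\Dom(e)$, then $\beta\in A_\xi$, $u^\beta_{\xi,e(\xi)}\in X$, and $t$ agrees with $\tau^\beta_{\xi,e(\xi)}$,
\item{$(\gamma)$} if $\xi\ne\eta$ are in $\Dom(e)$, then $B_\xi^\beta\cap B_\eta^\beta\subseteq X$.
\end{description}
We let $U_{\beta+1}$ be the union of the systems $t$ occurring in the generic filter. We let $f_\xi^{\beta+1}(\alpha)=u^\beta_{\xi,e(\xi)}$, for any $e$ occurring in it with $\xi\in\Dom(e)$.
\end{Definition}

The union of an increasing sequence of fewer than $\mu$ members of $Q_\beta$ is again a member. So the iteration is $(<\mu)$-complete, and every system on a closed set of fewer than $\mu$ atoms belongs to $V$. The next Claim shows that (i)--(iii) are maintained.

\begin{Claim}\label{density}
Work in $V[G_\beta]$, and let $(X,t,e)\in Q_\beta$.

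\noindent(1) For every $v\in I_{\beta+1}$ there is an extension $(X',t',e)$ in which $X'$ is the closure of $X\cup\{v\}$.

\noindent(2) Suppose that $\beta\in A_\xi$ and $\xi\notin\Dom(e)$, and that $\epsilon$ is not the last coordinate of any atom of height $\beta$ in $X$. Then there is an extension whose third component is $e\cup\{(\xi,\epsilon)\}$.
\end{Claim}

\begin{Proof}{Claim}
(1) Adding atoms one at a time and taking unions, we may assume that $v\notin X$ and that the predecessors of $v$ are in $X$. Let $X'=X\cup\{v\}$. If $v$ has height $\beta$, any extension of $t$ to $X'$ will do. Otherwise, by $(\gamma)$, $v\in B_\xi^\beta$ for at most one $\xi\in\Dom(e)$. Amalgamate $t$, the restriction of $U_\beta$ to $X'\cap I_\beta$ and, if there is such a $\xi$, the restriction of $\tau^\beta_{\xi,e(\xi)}$ to the part of $X'$ in its domain.

(2) For $\eta\ne\xi$, the set $B_\xi^\beta\cap B_\eta^\beta$ has at most one atom of each height in $A_\xi\cap A_\eta$ and no others. By (1) we may assume that $X$ includes these sets for all $\eta\in\Dom(e)$, and also the predecessors of $u=u^\beta_{\xi,\epsilon}$. This adds no atoms of height $\beta$, so $u\notin X$. Now amalgamate $t$ with $\tau^\beta_{\xi,\epsilon}\rest((X\cap B_\xi^\beta)\cup\{u\})$. \eop{density}
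\end{Proof}

\begin{Definition}
A condition $p\in P_\delta\cap{\cal D}$ is {\em complete} if, writing $h^p=\Dom(p)$, there are
\begin{itemize}
\item a set $w^p\subseteq\theta$ of size $<\mu$,
\item a closed set $X^p\subseteq\bigcup_TI^T$ of size $<\mu$, whose atoms have heights in $h^p$,
\item a system $t^p_T$ on each $X^p\cap I^T$,
\item a function $F^p$ on $\{(\xi,\beta):\xi\in w^p,\ \beta\in h^p\cap A_\xi\}$,
\end{itemize}
such that
\begin{description}
\item{(a)} $A_\xi\cap A_\eta\cap\delta\subseteq h^p$ for all $\xi\ne\eta$ in $w^p$,
\item{(b)} for $\beta\in h^p\cap H_T$ we have $p(\beta)=(X^p\cap I^T_{\beta+1},\,t^p_T\rest(X^p\cap I^T_{\beta+1}),\,e^p_\beta)$, where $\Dom(e^p_\beta)=\{\xi\in w^p:\beta\in A_\xi\}$,
\item{(c)} $p\rest\beta$ forces $u^\beta_{\xi,e^p_\beta(\xi)}=F^p(\xi,\beta)$ whenever the latter is defined.
\end{description}
We let $B^p_\xi=\{F^p(\xi,\beta):\beta\in h^p\cap A_\xi\}$ for $\xi\in w^p$, and $B_\xi^p=\emptyset$ otherwise.
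\end{Definition}

For $\xi\in w^p$, the condition $p$ forces $B_\xi^p=X^p\cap B_\xi^\delta$. In particular $B_\xi^p$ is closed.

\begin{Claim}\label{complete}
The complete conditions are dense in $P_\delta$.
\end{Claim}

\begin{Proof}{Claim}
Given $p_0$, use $(<\mu)$-completeness and Claim \ref{density} to build $p_0\le p_1\le\cdots$ as follows. For each $\beta\in\Dom(p_n)$, let $p_{n+1}\rest\beta$ decide the value $(X,t,e)$ of $p_n(\beta)$ and the atoms $u^\beta_{\xi,e(\xi)}$ for $\xi\in\Dom(e)$. Call the atoms and indices appearing in these values {\em mentioned}. At the following step, add to the domain the heights of all mentioned atoms, and the sets $A_\xi\cap A_\eta\cap\delta$ for distinct mentioned $\xi,\eta$. Also strengthen each coordinate $\beta\in H_T$ of the domain so that it includes all mentioned atoms of $I^T_{\beta+1}$ and all mentioned $\xi$ with $\beta\in A_\xi$.

Let $p(\beta)$ be the union of the values decided at $\beta$. By induction on $\beta$, $p\rest\beta$ is a condition above every $p_n\rest\beta$. The systems at different heights of $H_T$ agree, since $p$ forces them all to be restrictions of $U^T_\delta$. So $p$ is complete. \eop{complete}
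\end{Proof}

\begin{Claim}\label{cc}
$P_\delta$ is $\mu^+$-cc for every $\delta\le\lambda$.
\end{Claim}

\begin{Proof}{Claim}
We argue by induction on $\delta$. Suppose we are given $\mu^+$ complete conditions. By the induction hypothesis, for each $\xi$ and each $\beta\in A_\xi\cap\delta$ there are at most $\mu$ possible values of $F^p(\xi,\beta)$. Apply the $\Delta$-system lemma to the sets $h^p$, $w^p$ and $X^p$. Using $\mu^{<\mu}=\mu$, we find two of the conditions, $p$ and $q$, such that
\begin{equation}\label{agree}
t^p_T\mbox{ and }t^q_T\mbox{ agree for every }T,\mbox{ and }F^p\cup F^q\mbox{ is a function.}
\end{equation}
We shall show that they are compatible. Let $S=X^p\cup X^q$, $w=w^p\cup w^q$ and
\[
h=h^p\cup h^q\cup\bigcup\{A_\xi\cap A_\eta\cap\delta:\xi\ne\eta\mbox{ in }w\}.
\]
For $\xi\in w$ let $Z_\xi=B_\xi^p\cup B_\xi^q$. For $\xi\in w^p\cap w^q$ we have
\begin{equation}\label{traces}
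Z_\xi\cap X^p=B_\xi^p\quad\mbox{and}\quad Z_\xi\cap X^q=B_\xi^q.
\end{equation}
[Why? If $F^q(\xi,\beta)\in X^p$ then $\beta\in h^p$, so this atom equals $F^p(\xi,\beta)$.] For distinct $\xi,\eta\in w^p\cap w^q$ we have $Z_\xi\cap Z_\eta\subseteq X^p\cap X^q$. [Why? The height of a common atom lies in $A_\xi\cap A_\eta\cap\delta\subseteq h^p\cap h^q$.]

Thus for each $T$ we have a configuration in $V$. It is formed by $X^p\cap I^T$, $X^q\cap I^T$ and the sets $Z_\xi$ with $\xi\in w^p\cap w^q$ and $T_\xi=T$. Goodness will refer to these configurations and will always be computed in $V$. This makes sense, as all the systems involved belong to $V$.

We define a condition $r$ with domain $h$. By induction on $\beta\le\delta$ we arrange that $r\rest\beta$ is above $p\rest\beta$ and $q\rest\beta$, and forces:
\begin{description}
\item{(I)} for every $T$, the system $U^T_\beta\rest(S\cap I^T_\beta)$ is good;
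\item{(II)} the atoms $f_\xi^\beta(\alpha)$ such that $\xi\in w$, $g_\xi(\alpha)\in h\cap\beta$ and $(\xi,g_\xi(\alpha))\notin\Dom(F^p\cup F^q)$ are pairwise distinct and lie outside $S$.
\end{description}
Both statements persist at limits and at stages outside $h$. For (I) this uses the observation after Definition \ref{good}.

So let $\beta\in h\cap H_T$. Work in $V[G_\beta]$, where $r\rest\beta\in G_\beta$, and drop the index $T$. By (II) and the choice of $h$, for distinct $\xi,\eta\in w$ with $T_\xi=T_\eta=T$ we have
\begin{equation}\label{nocollision}
B_\xi^\beta\cap S=Z_\xi\cap I_\beta\quad\mbox{and}\quad B_\xi^\beta\cap B_\eta^\beta\subseteq S.
\end{equation}
Let $e=e^p_\beta\cup e^q_\beta$, where a missing term is taken to be empty. This is a function by (\ref{agree}). For $\xi\in w^p\cap w^q$ with $T_\xi=T$, define a system $\tau_\xi$ on $Z_\xi\cap I_{\beta+1}$ as follows. If $\xi\in\Dom(e)$, it is the restriction of $\tau^\beta_{\xi,e(\xi)}$. Otherwise the set is contained in $I_\beta$, and we take the restriction of $U_\beta$.

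We check the hypotheses of Claim \ref{online} for $C=S\cap I_\beta$, $C'=S\cap I_{\beta+1}$ and $t=U_\beta\rest C$. The remaining systems are the $\tau_\xi$ and the restrictions of $t^p$ and $t^q$ to $C'$. All of them agree with $U_\beta$, and $t^p$ agrees with $t^q$. By (\ref{traces}), the part of the domain of $\tau_\xi$ within $X^p$ is $B_\xi^p\cap I_{\beta+1}$. If $\beta\in h^p$, then $\tau_\xi$ and $t^p$ agree there because $p(\beta)\in Q_\beta$. If $\beta\notin h^p$, this set is contained in $I_\beta$, and both agree with $U_\beta$. The same applies to $q$. Finally, $\tau_\xi$ and $\tau_\eta$ overlap only inside $X^p$, where both agree with $t^p$.

Let $t'$ be the good system on $C'$ given by Claim \ref{online}. Then $(C',t',e)\in Q_\beta$. Indeed, clause $(\alpha)$ is clear, and $(\gamma)$ follows from (\ref{nocollision}). For $(\beta)$, let $\xi\in\Dom(e)$. By (\ref{nocollision}), the domain of $\tau^\beta_{\xi,e(\xi)}$ meets $C'$ in $Z_\xi\cap I_{\beta+1}$. If $\xi\in w^p\cap w^q$, we have $\tau_\xi\subseteq t'$. If $\xi\in w^p\setminus w^q$, then $\beta\in h^p$ and $Z_\xi\subseteq X^p$, so the agreement comes from $p(\beta)\in Q_\beta$. The remaining case is symmetric.

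This condition is above $p(\beta)$ and $q(\beta)$. Now use Claim \ref{density}(2) to add to it, one at a time, the indices $\xi\in w\setminus\Dom(e)$ with $\beta\in A_\xi$. Each receives an atom not used before. Let $r(\beta)$ be a name for the result. Then (I) and (II) hold at $\beta+1$. \eop{cc}
\end{Proof}

This proves (a).

For (b), $P$ has a dense subset of size $\theta$, so counting names gives $2^\lambda\le\theta$ in $V^P$. For each $\xi$, consider the function sending $\alpha<\mu$ to the last coordinate of $f_\xi^\lambda(\alpha)$. Given $\xi\ne\eta$ and a condition, choose $\alpha<\mu$ with $g_\xi(\alpha),g_\eta(\alpha)$ outside its domain. By Claim \ref{density}(2) we can make the two functions differ at $\alpha$. Hence $2^\mu\ge\theta$.

For (c), work in $V[G]$ and fix $T$. Realize $U^T_\lambda$ by a diagram $a$, and let $U=a[\widehat{I^T}]$. This is a model of size at most $\lambda$. Let $M\models T$ have size $\lambda$, and take a presentation as in Claim \ref{present}. By Claims \ref{complete} and \ref{cc} it has a name given by a code. That is, for some $\xi$ with $T_\xi=T$ the presentation is $\{\varphi:K_\xi(\varphi)\cap G\ne\emptyset\}$. By (\ref{delay}), its restriction to $\alpha+1$ is computed correctly at stage $g_\xi(\alpha)$. By induction, therefore, it equals $M_\xi^\lambda$. The map $f_\xi^\lambda$ carries it to a restriction of $U^T_\lambda$, and so gives an elementary embedding of $M$ into $U$. \eop{universal}

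\bigskip

It remains to arrange hypothesis (B). We state separately the last step of Baumgartner's construction, since we need its chain condition in \S\ref{negative}.

\begin{Claim}\label{thin} (Baumgartner \cite[\S6]{Ba})
Suppose that $\nu=\nu^{<\nu}<\lambda=\cf(\lambda)<\theta=\theta^\lambda$. Let $\langle A_\xi:\xi<\theta\rangle$ be subsets of $\lambda$ of size $\lambda$, with $|A_\xi\cap A_\eta|\le\nu$ for $\xi\ne\eta$. Then a $(<\nu)$-complete $\nu^+$-cc forcing of size $\theta$ adds sets $A'_\xi\subseteq A_\xi$ of size $\lambda$, with $|A'_\xi\cap A'_\eta|<\nu$ for $\xi\ne\eta$.
\end{Claim}

\begin{Proof}{Claim}
Conditions are families $p=\langle a^p_\xi:\xi\in w^p\rangle$ with $|w^p|<\nu$ and $a_\xi^p\in[A_\xi]^{<\nu}$. An extension enlarges $w^p$ and the sets $a_\xi^p$, without changing $a^p_\xi\cap a^p_\eta$ for distinct $\xi,\eta\in w^p$. Completeness and the required density are clear.

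Given $\nu^+$ conditions, we may assume that the sets $w^p$ form a $\Delta$-system with root $w$, and that the sets $\bigcup_\xi a^p_\xi$ form one with root $a$. Let $E$ be the union of $a$ and the sets $A_\xi\cap A_\eta$ for distinct $\xi,\eta\in w$. Then $|E|\le\nu$. So two of the conditions have the same $a_\xi^p\cap E$ for all $\xi\in w$. Their coordinatewise union extends both. \eop{thin}
\end{Proof}

\begin{Fact}\label{baum} (Baumgartner \cite[\S6]{Ba})
Assume GCH, and let $\nu\le\lambda<\theta$ be infinite regular cardinals. There is a $(<\nu)$-complete, $\lambda^+$-cc, cofinality preserving forcing of size $\theta$ which adds $\theta$ subsets of $\lambda$ of size $\lambda$, any two of which meet in fewer than $\nu$ points.
\end{Fact}

When $\lambda=\nu^{+n}$ with $n$ finite, this follows at once from Claim \ref{thin}. Add $\theta$ Cohen subsets of $\lambda$, regard them as branches through ${}^{<\lambda}2$, and thin out $n$ times.

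\medskip

\begin{Proof}{Conclusion}
Apply Fact \ref{baum} with $\nu=\mu^+$, and then Claim \ref{thin} with $\nu=\mu$. Both forcings are $(<\mu)$-complete, preserve cofinalities and preserve $\theta^\lambda=\theta$. So (A) and (B) of Theorem \ref{universal} hold in the extension, and we force with $P$. \eop{conclus}
\end{Proof}

\section{Consistency of the non-existence of universals for non-simple theories.}\label{negative}

We now show that, from $\mu^{++}$ on, no $\mu^+$-cc forcing over a suitable ground model can do for a non-simple theory what $P$ does for the simple ones.

\begin{Theorem}\label{nonsimple}
Suppose that in $V$ we have $2^\mu=\mu^+$, $\theta>\mu^{++}$, and $\chi^\mu<\theta$ for all $\chi<\theta$. Let $W$ be obtained from $V$ by adding $\theta$ Cohen subsets of $\mu^+$, and let $R\in W$ be any $\mu^+$-cc forcing. Then the following holds in $W^R$. If $T$ is not simple and $|T|\le\mu^{++}$, then no model of $T$ of size $<\theta$ embeds all the models of $T$ of size $\mu^{++}$.
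\end{Theorem}

\begin{Proof}{Theorem}
Let $\nu=\mu^+$. Write $W=V[\bar g]$, where $\bar g=\langle g_i:i<\theta\rangle$ and each $g_i:\nu\to\nu$ is generic for the tree ${\cal R}={}^{<\nu}\nu$. This tree has size $\nu$ and is the same in $V$ and $W$. The Cohen forcing is $\nu^+$-cc.

Work in $W$. Suppose that some condition forces that $T$ and $U$ form a counterexample, where $U$ has universe $\chi$ and $\nu\le\chi<\theta$. We may assume that it forces a formula $\varphi(x,y)$ to have the tree property with respect to a given $k<\omega$, and that it decides the lengths of $x$ and $y$. Let $\mathbb B$ be the Boolean completion of $R$ below this condition. Let $\mathbb B_0$ be the complete subalgebra generated by the values $\val{U\models\varphi(c,u)}$, for tuples $c,u$ from $\chi$. By the chain condition, $|\mathbb B_0|\le\chi^\mu<\theta$.

Identify the underlying set of $\mathbb B_0$ with an ordinal. The algebra $\mathbb B_0$ and the function $(c,u)\mapsto\val{U\models\varphi(c,u)}$ then belong to $V[\bar g\rest Z]$ for some $Z\subseteq\theta$ of size $<\theta$. Fix $Y\subseteq\theta\setminus Z$ of size $\nu^+$.

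By the tree property and compactness, in $W^{\mathbb B}$ there is $M\models T$ of size $\nu^+$, with tuples $a_\eta$ $(\eta\in{\cal R})$ and $b_i$ $(i\in Y)$, such that
\begin{description}
\item{(i)} $\{\varphi(x,a_{\eta^\frown j}):j<\nu\}$ is $k$-inconsistent for each $\eta$,
\item{(ii)} $M\models\varphi(b_i,a_{g_i\rest(\gamma+1)})$ for all $i\in Y$ and $\gamma<\nu$.
\end{description}
Let $f$ be a name for an embedding of $M$ into $U$. For $\eta\in{\cal R}$ and a tuple $u$ from $\chi$, let $e(\eta,u)$ be the least element of $\mathbb B_0$ above $\val{f(a_\eta)=u}$. For each $\eta$, at most $\mu$ of these are non-zero. So $e$ is coded by a set of $\nu$ ordinals, and it belongs to $V[\bar g\rest Z']$ for some $Z'$ of size $\le\nu$. Let $W'=V[\bar g\rest(Z\cup Z')]$, and choose $i\in Y\setminus Z'$.

Choose $c$ with $\val{f(b_i)=c}\ne0$. For $\eta\in{\cal R}$ put
\[
J(\eta)=\{j<\nu:\ e(\eta^\frown j,u)\wedge\val{U\models\varphi(c,u)}\ne0\mbox{ for some }u\}.
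\]
The function $J$ belongs to $W'$. An element of $\mathbb B_0$ meets $e(\eta,u)$ exactly when it meets $\val{f(a_\eta)=u}$. Hence
\[
j\in J(\eta)\iff\val{U\models\varphi(c,f(a_{\eta^\frown j}))}\ne0.
\]
By (i), it is forced that fewer than $k$ values of $j$ satisfy this formula. By the chain condition, $|J(\eta)|\le\mu$. Therefore $\{\eta^\frown j:j\notin J(\eta)\}$ is a dense subset of ${\cal R}$ lying in $W'$. As $g_i$ is generic over $W'$, there is $\gamma$ with $g_i(\gamma)\notin J(g_i\rest\gamma)$. This contradicts (ii) and the choice of $c$. \eop{nonsimple}
\end{Proof}

\begin{Conclusion}\label{exact}
Assume GCH. Let $\mu$ be regular and uncountable, let $\lambda\ge\mu^{++}$ be regular, and let $\theta$ be the successor of a regular cardinal $\ge\lambda$. There is a cofinality preserving extension in which $2^\mu=2^\lambda=\theta$, and in which the following are equivalent for every complete theory $T$ of size $<\mu$:
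\begin{description}
\item{(a)} $T$ is simple,
\item{(b)} $T$ has a universal model in $\lambda$,
\item{(c)} some family of fewer than $2^\mu$ models of $T$ of size $\lambda$ is jointly universal for the models of size $\lambda$.
\end{description}
In particular, it is consistent with ZFC that CH holds, $2^{\aleph_1}=\aleph_4$, and a countable complete theory has a universal model in $\aleph_3$ if and only if it is simple.
\end{Conclusion}

\begin{Proof}{Conclusion}
Apply Fact \ref{baum} with $\nu=\mu^+$. This adds no $\mu$-sequences, so the extension satisfies the hypotheses of Theorem \ref{nonsimple}. Add $\theta$ Cohen subsets of $\mu^+$ to obtain $W$. In $W$ we still have the almost disjoint family, and (A) of Theorem \ref{universal} holds. Let $R$ be the forcing of Claim \ref{thin} for $\nu=\mu$, followed by the forcing $P$ of Theorem \ref{universal}. Then $R$ is $(<\mu)$-complete and $\mu^+$-cc.

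In $W^R$, (a) implies (b) by Theorem \ref{universal}, and (b) trivially implies (c). If (c) holds, embed all the members of the family into one model of size $<\theta$. This model embeds every model of size $\mu^{++}$, so $T$ is simple by Theorem \ref{nonsimple}. \eop{exact}
\end{Proof}

\begin{Remark}
Theorem \ref{nonsimple} allows any $\mu^+$-cc forcing. So for $T\in W$ of size $<\mu$, with $W$ as in the last proof, $T$ is simple if and only if some $\mu^+$-cc extension of $W$ has a universal family for $T$ in $\lambda$ of size $<\theta$. This is the kind of property studied in \cite{DjSh614} for $\lambda=\mu^+$. There it is shared by some non-simple theories, while from $\mu^{++}$ on it singles out exactly the simple ones.
\end{Remark}

\begin{thebibliography}{DjSh614}

\bibitem[Ba]{Ba} J.~E.~Baumgartner, Almost-disjoint sets, the dense set problem and the partition calculus, {\em Ann. Math. Logic} 9 (1976), 401--439.

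\bibitem[Dz]{Dz} M.~D\v zamonja, Club guessing and the universal models, {\em Notre Dame J. Formal Logic} 46 (2005), 283--300.

\bibitem[DjSh614]{DjSh614} M.~D\v zamonja and S.~Shelah, On the existence of universal models, {\em Arch. Math. Logic} 43 (2004), 901--936.

\bibitem[Ki]{Ki} B.~Kim, Forking in simple unstable theories, {\em J. London Math. Soc.} 57 (1998), 257--267.

\bibitem[KP]{KP} B.~Kim and A.~Pillay, Simple theories, {\em Ann. Pure Appl. Logic} 88 (1997), 149--164.

\bibitem[KjSh409]{KjSh409} M.~Kojman and S.~Shelah, Nonexistence of universal orders in many cardinals, {\em J. Symbolic Logic} 57 (1992), 875--891.

\bibitem[Me]{Me} A.~Mekler, Universal structures in power $\aleph_1$, {\em J. Symbolic Logic} 55 (1990), 466--477.

\bibitem[PoSh]{PoSh} M.~Po\'or and S.~Shelah, Universal graphs between a strong limit singular and its power, arXiv:2201.00741.

\bibitem[Sh-c]{Sh-c} S.~Shelah, {\em Classification Theory and the Number of Nonisomorphic Models}, 2nd ed., North-Holland, 1990.

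\bibitem[Sh93]{Sh93} S.~Shelah, Simple unstable theories, {\em Ann. Math. Logic} 19 (1980), 177--203.

\bibitem[Sh175a]{Sh175a} S.~Shelah, Universal graphs without instances of CH: revisited, {\em Israel J. Math.} 70 (1990), 69--81.

\bibitem[Sh457]{Sh457} S.~Shelah, The universality spectrum: consistency for more classes, arXiv:math/9412229.

\bibitem[Sh500]{Sh500} S.~Shelah, Toward classifying unstable theories, {\em Ann. Pure Appl. Logic} 80 (1996), 229--255.

\bibitem[Sh1164]{Sh1164} S.~Shelah, Universality: new criterion for non-existence, arXiv:2108.06727.

\bibitem[Ul]{Ul} D.~Ulrich, Amalgamation and Keisler's order, arXiv:1811.09902.

\bibitem[Wa]{Wa} F.~O.~Wagner, {\em Simple Theories}, Kluwer, 2000.

\end{thebibliography}

\end{document}
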